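\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\Rep}{\text{Rep}}
\newcommand{\Tr}{\text{Tr}}
\newcommand{\un}{{\mathbf 1}}

\begin{document}

\title{Inducing ergodic actions of higher rank compact quantum groups from Levi subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G_q$, $0<q<1$, be the deformation of a compact simple Lie group of rank at least two. A unitary tensor functor from $\Rep(G_q)$ to a tensor $C^*$--category with irreducible unit is shown either to preserve quantum dimensions or to factor through a proper Levi subgroup. Outside a discrete set of values of $q$, every ergodic action of $G_q$ of full quantum multiplicity is induced from a Levi subgroup whose simple factors have rank one. This reduces the description of the compact quantum groups monoidally equivalent to $G_q$ to such subgroups, with no assumption on the dimensions of the representations. The dichotomy is extended to ergodic actions with finitely many irreducible equivariant modules.
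\end{abstract}

\section{Introduction}

When a compact group $G$ acts ergodically on a unital $C^*$--algebra, the spectrum of the centre is a coset space $K\backslash G$, and the whole action is induced from $K$. For a compact quantum group the subgroup is much harder to find. Wang \cite{Wang} showed that an ergodic action need not be a quotient space, even on a commutative algebra. Pinzari \cite{P} proved that a character of the algebra has a stabilizer and that, under faithfulness assumptions, the algebra embeds into the corresponding quotient space.

Her motivation came from abstract duality, the problem of realizing a tensor $C^*$--category in Hilbert spaces. By a theorem of Bichon, De Rijdt and Vaes \cite{BDV}, the realizations of the representation category of a compact quantum group, or {\it fibre functors}, correspond to its ergodic actions of full quantum multiplicity. They yield all the quantum groups monoidally equivalent to the given one. Apart from the translation action, these actions have no characters. Our purpose is to show that for the deformations $G_q$, $0<q<1$, of Lie groups of higher rank a stabilizer can be found nevertheless.

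The main result is the following dichotomy (Cor. 6.2). {\sl If $G$ is simple of rank at least two, a unitary tensor functor from $\Rep(G_q)$ to a tensor $C^*$--category with irreducible unit either preserves the intrinsic dimension of every object, or factors through the restriction to a proper Levi subgroup.}

Nothing of the kind holds in rank one. The fibre functors of $SU_q(2)$ were classified in \cite{BDV}, and its ergodic actions by De Commer and Yamashita \cite{DY}. They come in large continuous families, most of which fit neither alternative.

In higher rank the closest earlier work is that of Neshveyev and Yamashita \cite{NY2}. They proved that a fibre functor giving each representation its {\it classical} dimension factors through the maximal torus. In this way they solved, for quantum groups not of Kac type, Woronowicz's problem \cite{W} of finding those with the fusion rules and the dimensions of $SU(N)$. Their method rests on amenability of the classical dimension function. The other fibre functors give quantum groups which are not coamenable, and we know of no earlier structure theorem for them.

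The dichotomy covers these functors as well. For example, let $u$ be the fundamental representation of a compact quantum group with the fusion rules of $SU(N)$, and write its quantum dimension as $[N]_q$. A priori, $\dim u$ is only bounded by $[N]_q$, which is exponential in $N$. We show that $\dim u\leq N(q+q^{-1})/2$ unless $q^2+q^{-2}$ is an integer. If moreover $q+q^{-1}<3$, the hypothesis on dimensions in \cite{NY2} is automatic for every $N$ (Cor. 6.5).

The statement is modelled on the theorem of Nevo and Zimmer \cite{NZ} on stationary actions of higher rank Lie groups, extended to von Neumann algebras by Boutonnet and Houdayer \cite{BH}. The analogy treats the Drinfeld double of $G_q$ as a complex Lie group, as in Arano's proof of property (T) \cite{A}. We use none of these results, but we borrow two classical ideas from that subject: Furstenberg's proof of the Borel density theorem \cite{F}, and Mautner's lemma \cite{M}.

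In Sect. 2 we prove two estimates on representations with large highest weight. In Sect. 3 we recall the algebra of a tensor functor, constructed by Pinzari and Roberts \cite{PR} and by Neshveyev and Yamashita \cite{NY1}. Both $G_q$ and its dual act on it. In Sect. 4 a maximal invariant ideal of this algebra replaces the character of \cite{P}: either it produces a proper Levi subgroup, or it is zero. In the second case the algebra has a faithful state invariant under the dual. We show in Sect. 5 that this state is also invariant under every simple factor of rank at least two. The last section contains the main theorems and the applications to ergodic actions.

We do not classify the functors that preserve quantum dimensions. Among fibre functors they occur only for a discrete set of values of $q$, and an example shows that they cannot be excluded (Remark 2).

\section{Deformed Lie groups and Levi subgroups}

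Let $G$ be a compact connected Lie group, not necessarily semisimple, with maximal torus $T$, weight lattice $\Lambda=\hat T$ and simple roots $\alpha_i$, $i\in S$. Let $\varrho$ be half the sum of the positive roots, and $Q_+$ the monoid that they generate. We fix a Weyl invariant inner product on $\Lambda\otimes{\mathbb R}$ and a number $0<q<1$, and set $q_i=q^{\langle\alpha_i,\alpha_i\rangle/2}$. A dominant weight $\mu$ is {\it regular} if $\langle\mu,\alpha_i\rangle>0$ for all $i$. We write $\lambda\to\infty$ if $\langle\lambda,\alpha_i\rangle\to\infty$ for all $i$.

On a $\Lambda$--graded Hilbert space, $K_\mu$ denotes multiplication by $q^{\langle\mu,\nu\rangle}$ on the weight $\nu$, and $k_i=K_{\alpha_i/2}$. A representation of $G_q$ is a finite dimensional $\Lambda$--graded Hilbert space with operators $E_i$ of degree $\alpha_i$ and $F_i=E_i^*$, satisfying the quantum Serre relations and
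$$[E_i,F_j]=\delta_{ij}\frac{k_i^2-k_i^{-2}}{q_i-q_i^{-1}}.$$
On a tensor product $E_i$ acts as $E_i\otimes k_i+k_i^{-1}\otimes E_i$, and similarly for $F_i$. Let ${\cal U}$ be the $^*$--algebra generated by the $E_i$ and the $K_\mu$, $\mu\in\Lambda\otimes{\mathbb R}$. We write $(V,W)$ for the space of intertwiners, $\un$ for the tensor unit and $\iota$ for identity maps. The following facts are standard \cite{NT}, \cite{L}.

\begin{description}
\item{\rm (A)} The irreducibles $V_\lambda$ are labelled by the dominant weights and have the classical weight multiplicities. Let $v_\lambda$ and $w_\lambda$ be unit vectors of highest and lowest weight. For $\beta\in Q_+$, a weight differing by $\beta$ from the highest or the lowest one has multiplicity at most ${\sf p}(\beta)$, with equality for large $\lambda$. Here ${\sf p}$ is Kostant's partition function, which has polynomial growth.
\item{\rm (B)} $G_q$ is coamenable, so its dual has an invariant mean.
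\item{\rm (C)} Put $\rho=K_{-2\varrho}$. The vectors $R_V=\sum\bar e\otimes\rho^{1/2}e$ and $\bar R_V=\sum\rho^{-1/2}e\otimes\bar e$, summed over an orthonormal basis, form a standard solution of the conjugate equations. The intrinsic, or quantum, dimension is $d(V)=\Tr\rho=\Tr\rho^{-1}$. We write $\rho(e)$ for the eigenvalue on a weight vector $e$.
\item{\rm (D)} There is a braiding $\sigma_{V,W}\in(V\otimes W,W\otimes V)$ with
$$\sigma_{V,W}^*=\sigma_{W,V},\qquad\sigma_{V_\mu,W}(v_\mu\otimes\xi)=K_\mu\xi\otimes v_\mu.$$
For fixed $V$, it is a matrix of operators on $W$ whose entries are elements of ${\cal U}$ independent of $W$.
\item{\rm (E)} If $\xi\in W$ has weight $\nu$ and $\lambda$ is large, some intertwiner $\bar V_\lambda\otimes V_{\lambda+\nu}\to W$ takes $\bar v_\lambda\otimes v_{\lambda+\nu}$ to $\xi$ (\cite{L}, Sect. 23.3). If $\nu=0$ there is also one taking $\bar w_\lambda\otimes w_\lambda$ to $\xi$, as one sees by composing with the braiding.
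\end{description}

For a dominant $\mu$, the partial trace $C_\mu=(\Tr(\rho\,\cdot)\otimes\iota)(\sigma_{V_\mu,W}^*\sigma_{V_\mu,W})$ is an intertwiner given by an element of ${\cal U}$. On $V_\lambda$ it is a scalar $c_\mu(\lambda)$. Keeping only the term of $v_\mu$ in the trace, and noting that $\rho(v_\mu)\geq1$, we get
$$c_\mu(\lambda)\geq\|K_\mu\upharpoonright_{V_\lambda}\|^2.\eqno(2.1)$$

For $J\subset S$, the {\it Levi subgroup} $L_J$ of $G_q$ is obtained by retaining the grading and the $E_j$, $F_j$ with $j\in J$. It is the deformation of a compact connected group with maximal torus $T$ and simple roots indexed by $J$. Hence whatever we prove for $G_q$ applies to $L_J$.
\medskip

\noindent{\bf 2.1 Proposition} {\sl Every quantum subgroup $H$ of $G_q$ containing $T$ is one of the $L_J$.}\medskip

\noindent{\bf Proof} This is a known consequence of Soibelman's theorem \cite{S}, which says that every irreducible representation of $C(G_q)$ is a convolution product $\pi_{i_1}*\dots*\pi_{i_n}*\chi_t$. Here $\chi_t$ is the character defined by $t\in T$, and $\pi_i$ comes from the standard representation on $\ell^2({\mathbb N})$ of the copy of $SU_{q_i}(2)$ attached to $\alpha_i$. (The theorem passes from a finite cover of $G$ to $G$, because the irreducibles stay irreducible on the flag manifold \cite{SD}.)

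Let $J$ be the set of indices occurring in the irreducible representations of $C(H)$. They all factor through $C(L_J)$, so $H\subset L_J$. The counit factors through each $\pi_j$. Hence, for $i\in J$, $\pi_i*\chi_t$ factors through $C(H)$ for some $t$, and then for all $t$, as $T\subset H$. These representations separate $C(L_{\{i\}})$. So the intertwiners of $H$ commute with $E_i$ and $F_i$ for $i\in J$, and $L_J\subset H$.
\medskip

Let $N$ be the operator on $V_\lambda$ that multiplies by the height of $\beta$ the vectors whose weight exceeds the lowest one by $\beta$. Let $\Pi_n$ be its spectral projection for $[0,n]$. Estimates of the following kind are studied in \cite{BGN}; the one we need has a short proof.
\medskip

\noindent{\bf 2.2 Lemma} {\sl Fix a dominant weight $\kappa$. Let $t_\lambda\in(V_{\lambda+\kappa},V_\lambda\otimes V_\kappa)$ be an isometry, and put $P=1\otimes w_\kappa w_\kappa^*$. Then, for every $n$, $\|(1-P)t_\lambda\Pi_n\|\to0$ as $\lambda\to\infty$.}\medskip

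\noindent{\bf Proof} Consider the state $\omega_\lambda=\Tr(\rho^{-1}\cdot)/d(V_\lambda)$ of ${\cal B}(V_\lambda)$. Its density is proportional to $q^{2\langle\varrho,\beta\rangle}$ on the weight exceeding the lowest one by $\beta$. By (A) and dominated convergence, $\omega_\lambda(N)$ has a finite limit as $\lambda\to\infty$. Also, the density is bounded below on the range of $\Pi_n$, uniformly in $\lambda$.

The partial trace $(\iota\otimes\Tr(\rho^{-1}\cdot))(t_\lambda t_\lambda^*)$ lies in $(V_\lambda,V_\lambda)$, so it is a scalar. Hence $\omega_{\lambda+\kappa}(t_\lambda^*(x\otimes1)t_\lambda)=\omega_\lambda(x)$ for all $x$. Since $t_\lambda N=(N\otimes1+1\otimes N)t_\lambda$,
$$\omega_{\lambda+\kappa}(t_\lambda^*(1\otimes N)t_\lambda)=\omega_{\lambda+\kappa}(N)-\omega_\lambda(N)\to0.$$
The claim follows, because $1-P\leq1\otimes N$ and $t_\lambda^*(1-P)t_\lambda$ preserves weights.
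\medskip

\noindent{\bf 2.3 Lemma} {\sl Let $\xi\in W$ be a weight vector and $u\in{\cal U}$, and put $\xi_\lambda=\bar v_\lambda\otimes\xi\otimes v_\lambda$ for $\lambda$ dominant. Then $\sup_\lambda\|u\xi_\lambda\|<\infty$. Moreover, for every $\varepsilon>0$ there is a finite set of irreducibles such that, for all $\lambda$, the part of $u\xi_\lambda$ orthogonal to their isotypic components has norm less than $\varepsilon$.}\medskip

\noindent{\bf Proof} Let $M_n\subset\bar V_\lambda\otimes W\otimes V_\lambda$ be spanned by the vectors $\bar e\otimes\eta\otimes e'$, where $e$ and $e'$ have weights of the form $\lambda-\beta$ with $\beta$ of height at most $n$. The $E_i$ and $F_i$ map $M_n$ to $M_{n+1}$. We show that their norms on $M_n$ are bounded independently of $\lambda$.

Put $s=q^{\langle\lambda,\alpha_i\rangle/2}\leq1$. On the vectors in question, $k_i^{-1}$ in the first factor and $k_i$ in the third have norm $O(s)$. In either of these factors $E_i$ and $F_i$ have norm $O(s^{-1})$. Indeed, along an $\alpha_i$--string their squared coefficients are products of quantum integers $[a]_{q_i}[b]_{q_i}$, where $a$ is bounded in terms of $n$ and $b\leq2\langle\lambda,\alpha_i\rangle/\langle\alpha_i,\alpha_i\rangle+O(1)$. So each term of
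$$E_i\otimes k_i\otimes k_i+k_i^{-1}\otimes E_i\otimes k_i+k_i^{-1}\otimes k_i^{-1}\otimes E_i$$
is bounded on $M_n$, and likewise for $F_i$. As $\xi_\lambda\in M_0$ has the same weight as $\xi$, the first statement follows.

For the second, we may assume that $u$ is a monomial, so that $u\xi_\lambda$ has a fixed weight $\nu$. Let $\mu$ be regular. By $(2.1)$, $c_\mu(\kappa)$ is a proper function on the set of $\kappa$ for which $\nu$ is a weight of $V_\kappa$. It remains to apply the first statement to $C_\mu u$.

\section{The algebra of a tensor functor}

Let ${\cal T}$ be a tensor $C^*$--category with subobjects and direct sums, in which the commutative algebra $(\un,\un)$ is finite dimensional. Let $F:\Rep(G_q)\to{\cal T}$ be a unitary tensor functor. We suppress its tensor structure from the notation and put
$$D(V,W)=(F(V),F(W)).$$
These spaces are finite dimensional, since the objects have conjugates. We assume that $F$ is {\it connected}: for any two minimal projections $e$, $e'$ of $(\un,\un)$ there is a $V$ with $e\otimes1_{F(V)}\otimes e'\neq0$. This is automatic if $\un$ is irreducible. We say that $F$ {\it factors through} a subgroup $H$ if it is isomorphic to the restriction functor followed by a unitary tensor functor $\Rep(H)\to{\cal T}$.

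All actions are assumed faithful and nondegenerate. The next result is the duality of \cite{NY1} between unitary tensor functors and braided commutative Yetter--Drinfeld algebras, written in matrix form and for right actions. The algebra and its bimodules go back to \cite{PR}. We denote by $U^V\in{\cal B}(V)\otimes C(G_q)$ the unitary matrix of $V$.
\medskip

\noindent{\bf 3.1 Theorem} {\sl {\rm \cite{PR}, \cite{NY1}} There are a unital $C^*$--algebra ${\cal Y}$, an action $\delta:{\cal Y}\to{\cal Y}\otimes C(G_q)$, and unital $^*$--homomorphisms $\theta_V:{\cal Y}\to{\cal B}(V)\otimes{\cal Y}$ with $\theta_\un=\iota$ and $\theta_{V\otimes W}=(\iota\otimes\theta_W)\theta_V$, such that:
\begin{description}
\item{\rm a)} $D(V,W)$ is identified, compatibly with products and adjoints, with the space of matrices $m\in{\cal B}(V,W)\otimes{\cal Y}$ satisfying $(\iota\otimes\delta)(m)=(U^W_{13})^*m_{12}U^V_{13}$, and $F$ takes an intertwiner $a$ to $a\otimes I$;
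\item{\rm b)} the arrow $1_X\otimes m$ is the matrix $1\otimes m$, and the arrow $m\otimes1_X$ is the matrix $(\iota\otimes\theta_X)(m)$;
\item{\rm c)} $m\theta_V(y)=\theta_W(y)m$ for $m\in D(V,W)$ and $y\in{\cal Y}$.
\end{description}}

\noindent{\it Remark 1} If $F$ is the restriction to a subgroup $K$, then ${\cal Y}$ is the quotient space $K\backslash G_q$. If $F$ is a fibre functor, ${\cal Y}$ is the algebra of full quantum multiplicity of \cite{BDV}. It is then generated by the entries of unitaries $X^V\in{\cal B}(V,F(V))\otimes{\cal Y}$, and $\theta_V(y)=(X^V)^*(1\otimes y)X^V$.
\medskip

By a), the smooth part ${\cal Y}_\infty$ consists of the elements $r(\xi)$, with $r\in D(W,\un)$ and $\xi\in W$, and ${\cal U}$ acts on it by $u\triangleright r(\xi)=r(u\xi)$. The spectral subspaces are finite dimensional. The projections onto them are continuous and, by coamenability, separate the points of ${\cal Y}$.

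We write $m_{e,e'}=e^*me'$ for the entries of a matrix. If $y=r(\xi)$ and $e,e'\in V$ are weight vectors, b) and (C) give
$$\theta_V(y)_{e,e'}=\rho(e)^{-1/2}\big[R_V^*(1_{\bar V}\otimes r\otimes1_V)\big](\bar e\otimes\xi\otimes e').\eqno(3.4)$$

For $b\in{\cal B}(V\otimes W)\otimes{\cal Y}$ we define the partial traces
$$\Phi_V(b)=(\Tr(\rho\,\cdot)\otimes\iota)(b),\qquad\Psi_W(b)=(1\otimes\bar R_W^*)\,(\iota\otimes\theta_{\bar W})(b)\,(1\otimes\bar R_W).$$
They are completely positive, with values in ${\cal B}(W)\otimes{\cal Y}$ and ${\cal B}(V)\otimes{\cal Y}$ respectively. The map $\Psi_W$ commutes with taking entries in $V$, and hence with $\Phi_V$. On arrows they are the left and right inverses defined by $F(R_V)$ and $F(\bar R_W)$ \cite{LR}. In particular they take arrows to arrows and are faithful on them, and $\Psi_W$ is a $D(V,V)$--bimodule map.

Our main tool is the family of unital completely positive maps
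$${\cal L}_\lambda(y)=\theta_{V_\lambda}(y)_{v_\lambda,v_\lambda}.$$
Since $v_\lambda\otimes v_\mu$ is a highest weight vector, c) shows that ${\cal L}_\mu{\cal L}_\lambda={\cal L}_{\lambda+\mu}$.
\medskip

\noindent{\bf 3.2 Proposition} {\sl For $y\in{\cal Y}_\infty$ and $u\in{\cal U}$, the set of all $u\triangleright{\cal L}_\lambda(y)$, with $\lambda$ dominant, is relatively compact in norm.}\medskip

\noindent{\bf Proof} We may take $y=r(\xi)$ with $\xi$ a weight vector. By $(3.4)$, $u\triangleright{\cal L}_\lambda(y)=r_\lambda(u\xi_\lambda)$, where $r_\lambda\in D(\bar V_\lambda\otimes W\otimes V_\lambda,\un)$ satisfies
$$\|r_\lambda\|^2\leq\frac{d(V_\lambda)}{\rho(v_\lambda)}\|r\|^2\leq\|r\|^2\sum_{\beta\in Q_+}{\sf p}(\beta)q^{2\langle\varrho,\beta\rangle}<\infty.$$
By Lemma 2.3 the set is bounded and, for every $\varepsilon>0$, lies within $\varepsilon$ of a finite sum of spectral subspaces.
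\medskip

\noindent{\bf 3.3 Lemma} {\sl Let $y\in{\cal Y}_\infty$ have weight $\nu$, and put $v=v_\lambda$, $e=F_iv$. Then ${\cal L}_\lambda(y)$ has weight $\nu$, and
$$E_i\triangleright{\cal L}_\lambda(y)=q^{\langle\lambda,\alpha_i\rangle}{\cal L}_\lambda(E_i\triangleright y)+a\,\theta_{V_\lambda}(y)_{e,v},$$
$$F_i\triangleright{\cal L}_\lambda(y)=q^{\langle\lambda,\alpha_i\rangle}{\cal L}_\lambda(F_i\triangleright y)+b\,\theta_{V_\lambda}(y)_{v,e},$$
where $a$ and $b$ depend only on $\lambda$, $\nu$ and $i$. In particular, $E_i$ and $F_i$ commute with ${\cal L}_\lambda$ if $\langle\lambda,\alpha_i\rangle=0$.}\medskip

\noindent{\bf Proof} We have
$$E_i(\bar v\otimes\xi\otimes v)=q^{\langle\lambda,\alpha_i\rangle}\,\bar v\otimes E_i\xi\otimes v+E_i\bar v\otimes k_i\xi\otimes k_iv,$$
and $E_i\bar v$ is a multiple of $\bar e$. Now apply $(3.4)$. The computation for $F_i$ is the same. If $\langle\lambda,\alpha_i\rangle=0$ then $e=0$.

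\section{Invariant ideals and stabilizer subgroups}

The algebra ${\cal Y}$ need not have a character. We look for a subgroup starting from an ideal instead.
\medskip

\noindent{\bf 4.1 Definition} A closed two sided ideal ${\cal J}$ of ${\cal Y}$ is {\it invariant} if it is stable under $T$ and $\theta_V({\cal J})\subset{\cal B}(V)\otimes{\cal J}$ for all $V$. A state $\varphi$ is {\it invariant} if it is $T$--invariant and $(\iota\otimes\varphi)\theta_V(y)=\varphi(y)1$ for all $V$ and $y$.
\medskip

No invariance under $G_q$ is required. By Zorn's lemma we can fix a maximal proper invariant ideal ${\cal J}$. Put ${\cal Z}={\cal Y}/{\cal J}$. The action of $T$ and the maps $\theta_V$, $\Phi_V$, $\Psi_V$, ${\cal L}_\lambda$ descend to ${\cal Z}$. We say that a relation holds {\it over} ${\cal Z}$ if it holds after reducing all entries modulo ${\cal J}$.
\medskip

\noindent{\bf 4.2 Lemma} {\sl An element of $D(V,W)$ which vanishes over ${\cal Z}$ is zero.}\medskip

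\noindent{\bf Proof} If $m\neq0$ has its entries in ${\cal J}$, then $\Phi_V(m^*m)$ is a nonzero element of $(\un,\un)\cap{\cal J}$. So ${\cal J}$ contains a minimal projection $e$ of $(\un,\un)$. Given another one, $e'$, choose $X$ with $e\otimes1_X\otimes e'\neq0$. This projection is the matrix $\theta_X(e)(1\otimes e')$, which has entries in ${\cal J}$, and $\Phi_X$ takes it to a nonzero multiple of $e'$. Thus $I\in{\cal J}$, a contradiction.
\medskip

\noindent{\bf 4.3 Proposition} {\sl ${\cal Z}$ has a faithful invariant state $\varphi$.}\medskip

\noindent{\bf Proof} Take any state $\chi$ of ${\cal Z}$. The operators $(\iota\otimes\chi)\theta_{V_\lambda}(z)$ form a bounded function on the dual of $G_q$. Apply the invariant mean to it. Since $\theta_{V\otimes W}=(\iota\otimes\theta_W)\theta_V$, we obtain a state with $(\iota\otimes\varphi)\theta_V(z)=\varphi(z)1$. By $(3.4)$, the map $z\mapsto\theta_V(z)_{e,e'}$ shifts weights by the difference of those of $e'$ and $e$. Hence the identity persists after averaging $\varphi$ over $T$.

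Consider the closed left ideal ${\cal N}=\{z:\varphi(z^*z)=0\}$, which is stable under $T$. For $z\in{\cal N}$ we have $(\iota\otimes\varphi)(\theta_W(z)^*\theta_W(z))=0$, so the entries of $\theta_W(z)$ lie in ${\cal N}$. By Theorem 3.1 c),
$$z\,r(\xi)=\sum_er(e)\,\theta_W(z)_{e,\xi},\qquad r\in D(W,\un).\eqno(4.1)$$
So ${\cal N}$ is also a right ideal. It is invariant and proper, and vanishes by maximality of ${\cal J}$.
\medskip

We fix such a $\varphi$, and regard it also as a state of ${\cal Y}$.
\medskip

\noindent{\bf 4.4 Lemma} {\sl Let $z\in{\cal Z}$.
\begin{description}
\item{\rm a)} If ${\cal L}_\lambda(z)=z$, then $\theta_{V_\lambda}(z)_{e,v_\lambda}=\theta_{V_\lambda}(z)_{v_\lambda,e}=0$ for all $e\perp v_\lambda$.
\item{\rm b)} If $z$ is fixed by $T$ and by all the ${\cal L}_\lambda$, then $z$ is a scalar.
\end{description}}

\noindent{\bf Proof} a) Summing over an orthonormal basis containing $v=v_\lambda$, we have
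$$\sum_e\varphi\big((\theta_{V_\lambda}(z)_{e,v})^*\,\theta_{V_\lambda}(z)_{e,v}\big)=\varphi({\cal L}_\lambda(z^*z))=\varphi(z^*z).$$
The term $e=v$ already equals $\varphi(z^*z)$, so the other entries of the column vanish. The same argument applies to $z^*$.

b) We may assume $z=z^*$. Write $V=V_\lambda$. By Theorem 3.1 c), $\theta_{V\otimes\bar V}(z)\bar R_V=\bar R_Vz$. Multiplying on the left by $v_\lambda^*\otimes1$ and using a), we find $\theta_{\bar V}(z)\bar v_\lambda=\bar v_\lambda\otimes z$. Hence
$$\theta_{\bar V_\lambda\otimes V_\mu}(z)(\bar v_\lambda\otimes v_\mu)=\bar v_\lambda\otimes v_\mu\otimes z$$
for all $\lambda$, $\mu$. By (E), $\theta_W(z)=1\otimes z$ for every $W$, and $(4.1)$ shows that $z$ is central. If $s$ lies in the spectrum of $z$, then $z-s$ generates a proper invariant ideal of ${\cal Z}$. So $z=s$.
\medskip

For each dominant $\mu$, consider the state
$$\psi_\mu(m)=\varphi(m_{v_\mu,v_\mu})$$
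of the finite dimensional algebra $D(V_\mu,V_\mu)$. The two alternatives of our dichotomy arise according as these states are faithful or not. The first of the next two results is our analogue of the Borel density theorem.
\medskip

\noindent{\bf 4.5 Theorem} {\sl If some $\psi_\mu$ is not faithful, then $F$ factors through a proper Levi subgroup.}\medskip

\noindent{\bf Proof} Write $V=V_\mu$, $v=v_\mu$, and let $p\in D(V,V)$ be the support of $\psi_\mu$. Then $p\neq0,1$. Since $\varphi$ is faithful on ${\cal Z}$, $(1-p)v=0$ over ${\cal Z}$. We shall show that $p$ is a scalar matrix over ${\cal Z}$.

Let $W=V_\lambda$ and $n=(1_W\otimes(1-p))\sigma_{V,W}$. By (D), $n(v\otimes\xi)=0$ over ${\cal Z}$ for all $\xi\in W$. Hence $\psi_\mu(\Psi_W(n^*n))=0$, so that $p\Psi_W(n^*n)p=0$. Faithfulness of $\Psi_W$ gives $n(p\otimes1_W)=0$.

Multiply this on the left by $v_\lambda^*\otimes1$ and on the right by $1\otimes v_\lambda$. By (D), $(v_\lambda^*\otimes1)\sigma_{V,W}=K(1\otimes v_\lambda^*)$, with $K=K_\lambda\upharpoonright_V$. We obtain
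$$(1-p)Ka=0,\qquad\text{where }a=(\iota\otimes{\cal L}_\lambda)(p).\eqno(4.2)$$
As $0\leq a\leq1$, it follows that
$$KaK=pKaKp\leq\|K\|^2p.$$

We now work over ${\cal Z}$. Let $f$ be the spectral projection of $K$ for its largest eigenvalue. Then $faf\leq fpf$. Both sides have the same image under $\iota\otimes\varphi$, so they are equal. Thus the positive matrix $\|K\|^2p-KaK$ has zero compression to $f$, and therefore annihilates $f$. This means that $\|K\|\,pf=Kaf$. For weight vectors $e\in\ker f$ and $e'\in fV$ it reads
$$p_{e,e'}=c\,{\cal L}_\lambda(p_{e,e'}),\qquad0<c<1.$$
Since ${\cal L}_\lambda$ is a contraction, $p_{e,e'}=0$. So $p$ commutes with $f$, hence so does $a$, and $(4.2)$ restricts to $(1-f)V$. Repeating the argument for the successive eigenvalues, we find that $p$ commutes with $K_\lambda$ and that $a=p$.

This holds for every dominant $\lambda$. Therefore, over ${\cal Z}$, the matrix $p$ preserves weights, so its entries are fixed by $T$. They are also fixed by all the ${\cal L}_\lambda$. By Lemma 4.4 b), $p=p_0\otimes I$ over ${\cal Z}$, for a weight preserving projection $p_0$ on $V$. By Lemma 4.2, $p_0\neq0,1$.

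For representations $X$, $X'$ of $G_q$, let ${\cal E}(X,X')$ be the space of weight preserving linear maps $b:X\to X'$ such that $b\otimes I=m_b$ over ${\cal Z}$ for some $m_b\in D(X,X')$. By Lemma 4.2, $m_b$ is unique. By Theorem 3.1 a) and b), ${\cal E}$ is a tensor $^*$--category of Hilbert spaces containing $\Rep(G_q)$, and $b\mapsto m_b$ is a unitary tensor functor extending $F$.

Complete ${\cal E}$ under subobjects. By Tannaka--Krein duality (\cite{W}; \cite{P}, Theorem 3.9), the result is $\Rep(H)$ for a subgroup $T\subset H\subset G_q$, and $F$ factors through $H$. Since $p_0$ is an arrow of $H$, we have $H\neq G_q$. By Prop. 2.1, $H$ is a Levi subgroup.
\medskip

\noindent{\bf 4.6 Theorem} {\sl If $\psi_\mu$ is faithful for some regular $\mu$, then ${\cal J}=0$. Hence $\varphi$ is faithful on ${\cal Y}$.}\medskip

\noindent{\bf Proof} By finite dimensionality there is $c>0$ such that $\psi_\mu(t)\geq c^2\varphi(\Phi_{V_\mu}(t))$ for all positive $t\in D(V_\mu,V_\mu)$. For an irreducible $V$ put $K=K_\mu\upharpoonright_V$ and $\hat K=K/\|K\|$. We claim that
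$$\|Q\hat K\|_{\cal Z}\geq c\|Q\|,\qquad Q\in D(V,V),\eqno(4.3)$$
where the norm on the left is taken over ${\cal Z}$. The point is that $c$ does not depend on $V$.

Let $e$ be the spectral projection of $QQ^*$ for its largest eigenvalue. Put $m=eQ$, $\sigma=\sigma_{V_\mu,V}$ and
$$t=\Psi_V\big((1\otimes m)\sigma^*\sigma(1\otimes m^*)\big)\in D(V_\mu,V_\mu).$$
By (D), $t_{v_\mu,v_\mu}=\Psi_V(eQK^2Q^*e)$, so
$$\psi_\mu(t)\leq\|QK\|_{\cal Z}^2\,\varphi(\Psi_V(e)).$$
On the other hand, by $(2.1)$,
$$\Phi_{V_\mu}(t)=\Psi_V(mC_\mu m^*)\geq\|K\|^2\|Q\|^2\,\Psi_V(e).$$
The element $\Psi_V(e)$ of $(\un,\un)$ is positive and nonzero, so $\varphi(\Psi_V(e))>0$ by Lemma 4.2. This proves $(4.3)$.

Next let $y\in{\cal Y}_\infty$ have weight zero. By (E) and Frobenius reciprocity, $y=m_{w_\kappa,w_\kappa}$ for some $\kappa$ and some $m\in D(V_\kappa,V_\kappa)$. In the notation of Lemma 2.2, put
$$Q_\lambda=t_\lambda^*(1\otimes m)t_\lambda\in D(V_{\lambda+\kappa},V_{\lambda+\kappa}).$$
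Its diagonal entry at the lowest weight vector is $y$, so $\|y\|\leq\|Q_\lambda\|\leq\|m\|$.

Fix $n$, and let $n'=n+\|N\upharpoonright_{V_\kappa}\|$, so that $Q_\lambda\Pi_n=\Pi_{n'}Q_\lambda\Pi_n$. Since $P(1\otimes m)P=P\otimes y$, Lemma 2.2 gives, as $\lambda\to\infty$,
$$Q_\lambda\Pi_n=\Pi_{n'}t_\lambda^*P(1\otimes m)Pt_\lambda\Pi_n+o(1)=\Pi_n\otimes y+o(1).$$
As $\mu$ is regular, $\|(1-\Pi_n)\hat K\|\to0$ for $n\to\infty$, uniformly in $\lambda$. Therefore $\|Q_\lambda\hat K-\hat K\otimes y\|\to0$. Now $(4.3)$ yields $\|y\|_{\cal Z}\geq c\|y\|$.

By density, this inequality holds for every $T$--invariant $y\in{\cal Y}$. If ${\cal J}$ were nonzero, averaging a nonzero positive element of it over $T$ would give a contradiction.

\section{Invariance in higher rank}

So far the rank has played no role. Call a simple root {\it isolated} if it is orthogonal to all the others. The isolated roots correspond to the simple factors of rank one. The next proof is a version of Mautner's argument, carried out in norm with the help of Prop. 3.2.
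\medskip

\noindent{\bf 5.1 Theorem} {\sl Assume ${\cal J}=0$. If $\alpha_j$ is not isolated, then
$$\varphi(E_j\triangleright y)=\varphi(F_j\triangleright y)=0,\qquad y\in{\cal Y}_\infty.$$}

\noindent{\bf Proof} Put $\lambda=2\varrho-\alpha_j$. Then $\langle\lambda,\alpha_j\rangle=0$, and $\langle\lambda,\alpha_i\rangle>0$ for $i\neq j$. Let $y$ be a weight vector, and put
$$y_n=\frac1n\sum_{k=1}^n{\cal L}_{k\lambda}(y).$$
Fix a free ultrafilter on ${\mathbb N}$. The convex hull of a relatively compact set is relatively compact, so by Prop. 3.2 the norm limit
$$z(u)=\lim u\triangleright y_n$$
along the ultrafilter exists for every $u\in{\cal U}$. Moreover,
$$u\triangleright{\cal L}_\lambda(y_n)-u\triangleright y_n=\frac1n\,u\triangleright\big({\cal L}_{(n+1)\lambda}(y)-{\cal L}_\lambda(y)\big)\to0.$$
In particular, $z(1)$ is fixed by ${\cal L}_\lambda$.

Let $i\neq j$. Apply Lemma 3.3 to $y_n$ and pass to the limit. The last term tends to zero by Lemma 4.4 a), so
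$$z(E_i)=q^{\langle\lambda,\alpha_i\rangle}{\cal L}_\lambda(z(E_i)).$$
Since $q^{\langle\lambda,\alpha_i\rangle}<1$, we get $z(E_i)=0$. Likewise $z(F_i)=0$. A monomial $u$ in $E_j$ and $F_j$ commutes with ${\cal L}_\lambda$, so the same argument for $u\triangleright y$ gives
$$z(E_iu)=z(F_iu)=0,\qquad i\neq j.\eqno(5.1)$$

Let $z'$ be the component of $z(1)$ in some spectral subspace. By continuity, the corresponding component of $z(u)$ is $u\triangleright z'$, for all $u\in{\cal U}$. Let $M$ be the span of the $u\triangleright z'$, with $u$ a monomial in $E_j$ and $F_j$. It is spanned by weight vectors, and by $(5.1)$ it is annihilated by $E_i$ and $F_i$ for $i\neq j$. The commutation relation of $E_i$ and $F_i$ shows that all the weights of $M$ are orthogonal to $\alpha_i$.

Now choose $i\neq j$ with $\langle\alpha_i,\alpha_j\rangle\neq0$. No two weights of $M$ can differ by $\alpha_j$, so $E_j$ and $F_j$ vanish on $M$. As the spectral subspace was arbitrary, $z(E_j)=z(F_j)=0$.

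Finally, $\varphi{\cal L}_\lambda=\varphi$ and $E_j$ commutes with ${\cal L}_\lambda$. Hence $\varphi(E_j\triangleright y)=\varphi(E_j\triangleright y_n)$ for all $n$, and the limit is $\varphi(z(E_j))=0$. The same holds for $F_j$.
\medskip

\noindent{\bf 5.2 Corollary} {\sl Assume ${\cal J}=0$. Let $V$ be an irreducible representation on which $E_i=0$ for all isolated $\alpha_i$. Then
$$\varphi(\Phi_V(m))=\varphi(\Psi_V(m)),\qquad m\in D(V,V).$$}

\noindent{\bf Proof} Put $m_0=(\iota\otimes\varphi)(m)\in{\cal B}(V)$ and $r=R_V^*(1\otimes m)\in D(\bar V\otimes V,\un)$. Consider the functional
$$\zeta\in\bar V\otimes V\mapsto\varphi(r(\zeta))=R_V^*(1\otimes m_0)\zeta.$$
It is $T$--invariant. It vanishes on the ranges of $E_j$ and $F_j$, by Theorem 5.1 if $\alpha_j$ is not isolated and trivially otherwise. So it is an intertwiner, and $m_0$ is a scalar. By invariance of $\varphi$,
$$\varphi(\Psi_V(m))=\bar R_V^*(m_0\otimes1)\bar R_V=d(V)m_0=\Tr(\rho m_0)=\varphi(\Phi_V(m)).$$

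\section{Tensor functors and induced actions}

We can now put the pieces together. Call an irreducible representation of $L_J$ {\it of higher rank type} if $E_j$ vanishes on it whenever $\alpha_j$ is isolated in $J$. In other words, the simple factors of rank one act trivially. We write $d_J$ for the quantum dimension in $\Rep(L_J)$.
\medskip

\noindent{\bf 6.1 Theorem} {\sl Let $G$ be a compact connected Lie group and $0<q<1$. Let ${\cal T}$ be a tensor $C^*$--category with subobjects, direct sums and finite dimensional $(\un,\un)$. Every connected unitary tensor functor $F:\Rep(G_q)\to{\cal T}$ factors through a unitary tensor functor $F_J:\Rep(L_J)\to{\cal T}$, for some $J\subset S$, with the following property. There is a faithful state $\varphi$ of $(\un,\un)$ such that
$$\varphi\circ\Phi_V=\varphi\circ\Psi_V\quad\text{on }(F_J(V),F_J(V))$$
for every irreducible $V$ of $L_J$ of higher rank type. Here $\Phi_V$ and $\Psi_V$ are defined by the standard solutions in $\Rep(L_J)$.

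If $\un$ is irreducible, then $d(F_J(V))=d_J(V)$ for all such $V$.}\medskip

\noindent{\bf Proof} Choose $J$ minimal such that $F$ factors through $L_J$. The functor $F_J$ is connected, and factors through no proper Levi subgroup of $L_J$. We apply Sections 3 to 5 to it. By Theorem 4.5 all the $\psi_\mu$ are faithful. By Theorem 4.6, ${\cal J}=0$. The first statement is then Cor. 5.2.

If $\un$ is irreducible, a solution of the conjugate equations whose left and right inverses agree is standard \cite{LR}. So $d(F_J(V))=\|R_V\|^2=d_J(V)$.
\medskip

If $G$ is simple of rank at least two and $J=S$, every irreducible is of higher rank type. We have thus proved the following.
\medskip

\noindent{\bf 6.2 Corollary} {\sl Let $G$ be simple of rank at least two, $0<q<1$, and let ${\cal T}$ have irreducible unit. A unitary tensor functor $F:\Rep(G_q)\to{\cal T}$ either satisfies $d(F(V))=d(V)$ for all $V$, or factors through a proper Levi subgroup.}\medskip

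We translate this into the language of ergodic actions. If a subgroup $K$ of $G_q$, with quotient map $\pi$, acts on ${\cal N}$ by $\gamma$, the {\it induced algebra} is
$$\{x\in{\cal N}\otimes C(G_q):(\gamma\otimes\iota)(x)=(\iota\otimes(\pi\otimes\iota)\Delta)(x)\},$$
with the action $\iota\otimes\Delta$. It contains the quotient space $K\backslash G_q$.

By \cite{DY}, an ergodic action on ${\cal C}$ is equivalent to a connected module $C^*$--category over $\Rep(G_q)$ with a distinguished irreducible object. The category is that of the finitely generated projective equivariant Hilbert ${\cal C}$--modules, and the object is ${\cal C}$. We say that the action has {\it finite type} if the set $X$ of classes of irreducible objects is finite. The module structure is then a connected unitary tensor functor $F$ into the category of $X\times X$--graded finite dimensional Hilbert spaces. The matrix $(\dim F(V)_{xy})$ is the {\it fusion matrix} of $V$. The actions of full quantum multiplicity are those for which $X$ is a point.
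\medskip

\noindent{\bf 6.3 Theorem} {\sl Every ergodic action of $G_q$ of finite type is induced from an ergodic action of finite type of a Levi subgroup $L_J$ with the following property. For each irreducible $V$ of $L_J$ of higher rank type, the fusion matrix of $V$ has Perron--Frobenius eigenvalue $d_J(V)$. In particular, if the $q_i$ are transcendental, all the simple factors of $L_J$ have rank one.}\medskip

\noindent{\bf Proof} Apply Theorem 6.1 to $F$. The functor $F_J$ and the distinguished point $o\in X$ define an ergodic action of $L_J$ on an algebra ${\cal N}$, with multiplicity spaces $F_J(V)_{oo}$. By Frobenius reciprocity (\cite{P}, Theorem 5.5), the multiplicity space of a representation $W$ of $G_q$ in the induced algebra is $F_J(W\upharpoonright_{L_J})_{oo}=F(W)_{oo}$. This identification is given by the counit, so it respects products and adjoints. Hence the induced algebra and ${\cal C}$ have isomorphic smooth parts. By coamenability they are isomorphic.

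Let $e_x$, $x\in X$, be the minimal projections of $(\un,\un)$, and let $V$ be of higher rank type. A solution of the conjugate equations for $F_J(V)$ determines positive invertible operators $a_{xy}$ on $F_J(V)_{xy}$ such that
$$\Phi_V(m)=\Tr(a_{xy}m)e_y,\qquad\Psi_V(m)=\Tr(a_{xy}^{-1}m)e_x$$
for $m\in{\cal B}(F_J(V)_{xy})$. By Theorem 6.1, $a_{xy}$ is the scalar $(\varphi(e_x)/\varphi(e_y))^{1/2}$. The identity $\Phi_V(1)=d_J(V)$ becomes
$$\sum_x\varphi(e_x)^{1/2}\dim F_J(V)_{xy}=d_J(V)\,\varphi(e_y)^{1/2}.$$
So $d_J(V)$ is an eigenvalue with a strictly positive eigenvector.

Suppose that $L_J$ has a simple factor of rank at least two, and let $\alpha_s$ be a shortest simple root of that factor. Its adjoint representation $V$ is of higher rank type, and $d_J(V)$ is a nonconstant Laurent polynomial in $q_s$ with integer coefficients. It is an eigenvalue of an integer matrix, so $q_s$ is algebraic.
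\medskip

For fibre functors the exceptional values of $q$ can be located more precisely.
\medskip

\noindent{\bf 6.4 Theorem} {\sl In Theorem 6.1, assume that $\un$ is irreducible and that all objects of ${\cal T}$ have integer dimension, as is the case for Hilbert spaces.
\begin{description}
\item{\rm a)} If none of the numbers $q_i^2+q_i^{-2}$ is an integer, all the simple factors of $L_J$ have rank one. For such $q$, every ergodic action of $G_q$ of full quantum multiplicity is induced from a Levi subgroup of this kind.
\item{\rm b)} If $q_i>(\sqrt5-1)/2$ for all $i$, then $d(F(V))=\dim V$ for all $V$.
\end{description}}

\noindent{\bf Proof} a) Suppose that $L_J$ has a simple factor of rank at least two. Take $V$ and $\alpha_s$ as at the end of the previous proof, and put $x=q_s^2$. The eigenvalues on $V$ of the operator $\rho$ of $L_J$ are integer powers of $x$, and include $x^{\pm1}$. Let $x^{\pm h}$ be the extreme ones.

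Up to sign, the coefficients of the characteristic polynomial of $\rho$ are the quantum dimensions of the representations whose characters are those of the exterior powers of $V$. These representations are sums of irreducibles of higher rank type, so the coefficients are integers by Theorem 6.1. Thus $x^{\pm1}$ are algebraic integers, and every automorphism of $\overline{\mathbb Q}$ permutes the eigenvalues. If it takes $x$ to $x^n$, then $x^{nh}$ is an eigenvalue, which forces $n=\pm1$. Hence $x+x^{-1}$ is a rational algebraic integer, contrary to the hypothesis. The statement on actions follows as in Theorem 6.3.

b) Here $2<q_i^2+q_i^{-2}<3$, so a) applies. The map $V\mapsto d(F_J(V))$ is a character of the representation ring of $L_J$. So it is given by evaluating classical characters at a point $t$ of the complexified torus.

For $j\in J$, let $V$ be the three dimensional representation of $L_J$ with highest weight $\alpha_j$. A unitary tensor functor does not increase dimensions, and by coamenability no dimension function is smaller than the classical one \cite{NT}. So
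$$3\leq d(F_J(V))\leq1+q_j^2+q_j^{-2}<4.$$
Therefore $1+\alpha_j(t)+\alpha_j(t)^{-1}=3$, that is, $\alpha_j(t)=1$. It follows that $t$ acts on each irreducible of $L_J$ as a scalar, which must be positive. Conjugate objects have equal dimensions, so the scalar is $1$.
\medskip

By the theorem of Kazhdan and Wenzl \cite{KW}, in the unitary form of Jordans \cite{J}, the representation category of a compact quantum group with the fusion rules of $SU(N)$ is $\Rep(SU_q(N))$, for a unique $0<q\leq1$, with associator twisted by a $3$--cocycle $\omega$ on ${\mathbb Z}/N$. The fundamental representation $u$ has quantum dimension $[N]_q$.
\medskip

\noindent{\bf 6.5 Corollary} {\sl Consider a compact quantum group with the fusion rules of $SU(N)$, for which $q^2+q^{-2}$ is not an integer. Then
$$\dim u\leq\frac N2(q+q^{-1}).$$
If in addition $q+q^{-1}<3$, all its representations have the classical dimensions. It is then one of the quantum groups classified in \cite{NY2}, obtained from $SU_q(N)$ by twisting with a $2$--cochain on the dual of the maximal torus.}\medskip

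\noindent{\bf Proof} Record the degree in ${\mathbb Z}/N$ of each representation. The fibre functor then becomes a unitary tensor functor from $\Rep(SU_q(N))$ to the category of ${\mathbb Z}/N$--graded Hilbert spaces with associator $\omega^{-1}$. In that category intrinsic and ordinary dimensions agree. The hypothesis excludes $q=1$, so Theorem 6.4 a) applies.

The fundamental representation therefore splits under $L_J$ into summands of dimension one or two. Under $F_J$ the former keep dimension one, while the latter acquire an integer dimension between $2$ and $q+q^{-1}$. This gives the bound. If $q+q^{-1}<3$, all these dimensions are classical. Together with the one dimensional representations, the summands generate the representation ring of $L_J$, so all dimensions are classical. Since $N<[N]_q$, the quantum group is not of Kac type, and \cite{NY2} applies.
\medskip

\noindent{\it Remark 2} Neither the factors of rank one nor the arithmetic condition can be removed from Theorem 6.4 a). For small $q$, the fibre functors of $SU_q(2)$ of dimension larger than two \cite{BDV} give fibre functors of a Levi subgroup $L_{\{i\}}$, and hence of $G_q$, which do not factor through $T$.

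As for the arithmetic condition, Jaeger's spin model on the Higman--Sims graph \cite{Ja}, in Kuperberg's interpretation \cite{K}, provides a fibre functor of the deformation of $SO(5)$ with $q_s^2+q_s^{-2}=3$. It takes the representations of dimensions $5$ and $10$ to Hilbert spaces of dimensions $22$ and $77$, which are their quantum dimensions. Fibre functors of this kind play the role of lattices in the analogy with semisimple groups. We do not know for which other pairs $(G,q)$ they exist.

\end{document}
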